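# Length-Bounded Maximum Flow in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In this article, we study flows in directed graphs where every unit of flow must travel along a route of length at most $L$. The known approximation schemes that respect this bound take time either quadratic in the number $m$ of edges, or $m$ times a polynomial in $L$. For non-negative integer lengths and integer capacities of at most $U$, we obtain

- a deterministic algorithm that computes a $(1-\epsilon)$-approximate maximum length-bounded $s$-$t$ flow, and a fractional cut certifying its value, in time $m^{1+o(1)}\,\mathrm{poly}(\epsilon^{-1}\log(mLU))$. No route exceeds the bound $L$.
- a deterministic algorithm for length-bounded concurrent flow with $k$ commodities that is slower by a factor of $k\,\mathrm{polylog}(k)$.

Our approach resembles an idea from Probst Gutenberg's thesis on partially dynamic digraphs: distance can be replaced by the number of separator crossings, where an edge joins a separator with probability proportional to its weight.

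# 1 Introduction

## 1.1 Problem Statement

The input is a digraph $G=(V,E)$ with $n$ vertices and $m\ge n$ edges, capacities $u:E\to\{1,\dots,U\}$, lengths $\ell:E\to\mathbb Z_{\ge0}$, and an accuracy $\epsilon>0$.

**Length-Bounded Maximum Flow.** We are also given vertices $s\ne t$ and an integer $L\ge1$. An $s$-$t$ walk $P$ is *short* if $\ell(P)\le L$. An *$L$-flow* $f$ assigns non-negative values to short walks, and $\mathrm{val}(f)$ is their sum. The *load* $f(e)$ is the total value of the walks through $e$, counted with multiplicity. The *congestion* is $\max_e f(e)/u(e)$, and $f$ is *feasible* if its congestion is at most $1$. The goal is a feasible $L$-flow of maximum value. Removing a cycle from a walk increases neither its length nor any load, so the optimum over simple paths is the same.

**Moving Cuts.** A *moving cut* is a function $w:E\to\mathbb R_{\ge0}$ with $w(P)\ge1$ for every short walk $P$. Its *size* is $u\cdot w=\sum_e u(e)w(e)$. Every feasible $L$-flow satisfies $\mathrm{val}(f)\le f\cdot w\le u\cdot w$.

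**Length-Bounded Concurrent Flow.** Here there are $k$ commodities. Commodity $i$ has terminals $s_i\neq t_i$, a demand $d_i\in\{1,\dots,U\}$ and a bound $L_i\in\{1,\dots,L\}$. The goal is the largest $\alpha$ for which $L_i$-flows of values $\alpha d_i$ jointly respect the capacities.

**Output Model.** We write $\lambda=\epsilon^{-1}\log_2(kmLU)$, with $k=1$ for a single commodity. Listing the routes of a flow can take $\Omega(mn)$ space even without a length bound. We therefore return flows in *compact form*. This consists of all loads, the values of $m\,\mathrm{poly}(\lambda)$ walks, and a data structure that outputs any of these walks in time $\mathrm{poly}(\lambda)$ per edge.

## 1.2 Motivation

A length bound expresses a deadline that every unit of flow has to meet, whereas a cost constrains only the average route. Length-bounded flows also serve as a subroutine:

- Fleischer and Skutella [FS07] use them to approximate multicommodity flows over time.
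- Haeupler, Hershkowitz and Saranurak [HHS23] use them to find short disjoint paths and the cutmatches needed for length-constrained expander decompositions.

Ordinary flows can be computed in almost-linear time [CKL+22, BCK+23]. To our knowledge, it has been open whether length-bounded flows can be approximated equally fast, even for unit lengths and constant $\epsilon$.

## 1.3 Previous Work

**Exact Algorithms.** For unit lengths, the problem is a linear program over $L+1$ copies of $G$ that share their capacities. For general lengths, it is NP-hard [BEH+10], so some approximation is necessary.

**Path-by-Path Schemes.** The method of Garg and Könemann [GK07] reduces the problem to $\tilde O(m/\epsilon^2)$ computations of an approximately lightest short path. This gives approximation schemes for general lengths [Bai03], and time $O(\epsilon^{-2}m^2L\log L)$ for unit lengths [AKV20]. The resulting bound is quadratic in $m$ even if each path is found in linear time.

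**Schemes for Small Length Bounds.** The closest earlier result is that of [HHS23], who compute a $(1-\epsilon)$-approximate $L$-flow and a moving cut in time $\tilde O(m\,\mathrm{poly}(L,1/\epsilon))$. Their algorithm also runs in parallel and distributed models. Its running time is almost-linear only when $L=m^{o(1)}$.

**Relaxing the Length Bound.** Minimum-cost flow yields a flow of the optimal value whose average route has length at most $L$. By Markov's inequality, half of it travels on routes of length at most $2L$; see [HJS26] for a recent use of such averaging. This argument does not bring both losses close to $1$.

## 1.4 Related Work

**Restricted Shortest Paths.** Finding a single lightest short path is the restricted shortest path problem. Its classic approximation schemes are [Has92, LR01]. For digraphs, faster approximation algorithms were given in [ABK25], and a deterministic near-linear one by Ashvinkumar [Ash26]. Computing an exactly lightest path with at most $L$ edges needs time $(mL)^{1-o(1)}$ under standard hypotheses [KP23]. We claim nothing new about single paths.

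## 1.5 Contribution

Our main result reduces the dependence on $L$ from polynomial to polylogarithmic.

**Theorem 1.1.** *There is a deterministic algorithm that computes a feasible $L$-flow $f$ in compact form and a moving cut $w$ with*
$$\mathrm{val}(f)\ge(1-\epsilon)\,u\cdot w$$
*in time $m^{1+o(1)}\,\mathrm{poly}(\lambda)$.*

**Theorem 1.2.** *There is a deterministic algorithm that computes a $(1-\epsilon)$-approximate length-bounded concurrent flow for $k$ commodities, each in compact form, in time $k\,m^{1+o(1)}\,\mathrm{poly}(\lambda)$.*

Both algorithms respect lengths and capacities exactly. We have not optimized the polynomial in $\lambda$.

**Related Techniques.** Our techniques resemble three ideas from the thesis [PG20], whose relevant chapters are based on joint work with Bernstein, Saranurak and Wulff-Nilsen:

- *$S$-distances* (Chapter 3) count only the separator crossings of a path, so that polylogarithmic depth suffices.
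- *Random separators* (Chapter 4) contain each edge with probability at most proportional to its weight.
- *Congestion balancing* (Chapter 5) lets capacities grow by doubling and charges a cost logarithmic in the capacity.

We use Knuth's extension of Dijkstra's algorithm [Knu77], pessimistic estimators [Rag88], and multiplicative weights [PST95, GK07] with a round-robin order on the commodities [Rad97]. Our price updates can be viewed as a discrete form of entropy-regularized dual descent. The new part is to count separator crossings on flows, and to combine this with a halving argument that enforces $L$ exactly.

## 1.6 Organisation

Section 2 fixes notation and states the results that we cite. Section 3 proves Theorem 1.1, and Section 4 proves Theorem 1.2. Section 5 lists open problems.

# 2 Preliminaries

**Notation.** We write $x^+=\max\{x,0\}$. We set $M=L+1$ and define the *gain* of an $s$-$t$ walk by
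$$\mathrm{gain}(P)=M-\ell(P).$$
Gains are integers, and a walk is short if and only if its gain is positive. We assume that $G$ has no loops and no edges longer than $L$, and that $\epsilon\le1/4$ is a power of two.

**Numbers.** A rational is *dyadic* if its denominator is a power of two. Our algorithms compute with rationals of $\mathrm{poly}(\lambda)$ bits, and the cost of arithmetic is included in the factor $\mathrm{poly}(\lambda)$.

**Minimum-Cost Circulations.** For arc costs $c$ and node potentials $\pi$, the *reduced cost* of an arc is $c^\pi(x,x')=c(x,x')+\pi(x)-\pi(x')$.

**Theorem 2.1** ([BCK+23]). *Consider a network with $m'$ arcs whose capacities and costs are integers of absolute value at most $B$. In deterministic time $m'^{1+o(1)}\mathrm{polylog}(B)$, one can compute an integral minimum-cost circulation and integral potentials such that all arcs of negative reduced cost are saturated and all arcs of positive reduced cost are empty.*

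The potentials are distances in the residual network, and can also be found with [HJS25]. We call the negated minimum cost the *profit* $\Pi$. Every circulation $g$ has $c\cdot g=c^\pi\cdot g$. Hence, for all potentials $\pi$,
$$\Pi\le\sum_{\text{arcs }\xi}\mathrm{cap}(\xi)\,(-c^\pi(\xi))^+, \tag{1}$$
and equality holds for the potentials of Theorem 2.1.

**Theorem 2.2** (Cycle cancelling [ST83]). *Given non-negative integers $y$ on the $m'$ edges of a digraph, one can find with $O(m'\log m')$ operations an integral circulation $0\le y^\circ\le y$ such that the support of $y-y^\circ$ is acyclic.*

**Chernoff Bound.** If $S$ is a sum of independent $\{0,1\}$-variables with $\mathbb E[S]\le\bar S$, then $\mathbb P[S\ge\bar S+x]\le\exp(-x^2/(2\bar S+x))$ for all $x>0$.

# 3 A Deterministic Algorithm for Length-Bounded Maximum Flow

In this section, we prove Theorem 1.1. Most of the work goes into the following lemma.

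**Lemma 3.1** (Halving). *Let $\eta\le1/8$ be the reciprocal of a positive integer, and let $X=\eta^{-2}\lceil2\ln(1000M)\rceil$. Suppose we are given weights $w\ge0$, a dyadic $F>0$ and an integer $\Gamma\ge1$ such that every $s$-$t$ walk with $w(P)\le1$ has gain at most $\Gamma$. Then we can compute one of the following:*

- *(a) an $L$-flow in compact form, with dyadic values, of value $F/32$ and congestion at most $X$, all of whose walks have $w(P)\le1$;*
- *(b) weights $z\ge0$ with $u\cdot z\le F/4$, such that every $s$-$t$ walk with $(w+z)(P)\le1-4\eta$ has gain at most $\Gamma/2$.*

*If $1/\eta$ and the bit lengths of the given numbers are $\mathrm{poly}(\lambda)$, the running time is $m^{1+o(1)}\mathrm{poly}(\lambda)$.*

## 3.1 Overview

**High-level Framework.** Given weights $w$, call a walk *light* if $w(P)\le1$. The multiplicative weights method finishes in $\mathrm{poly}(\lambda)$ rounds if each round routes the whole demand, with congestion $\mathrm{poly}(\lambda)$, on walks that are both short and light. It tolerates a small error in the weight, but we can allow none in the length.

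**Counting Separator Edges.** Suppose each edge joined a separator independently with probability $p(e)=Xw(e)$. The number of separator edges on a fixed path would then estimate its weight, and $X$ layers would suffice to track this number. However, an algorithm that sees the separator might select one of the exponentially many heavy walks that happens to avoid it.

We therefore apply the separator to the flow. Of the flow that crosses $e$, a fraction $p(e)$ moves up one layer, which we call a *tick*. However the flow is routed, very little of it can then collect much weight with few ticks.

**Congestion Balancing.** An ordinary network cannot force flow to split in fixed proportions. We put a price on each deviation and adjust the prices repeatedly. To keep the flow stable under these adjustments, we route it through parallel arcs whose capacities double as their costs grow linearly.

**Exact Lengths.** Suppose that no light walk has gain above $\Gamma$. If a flow on light walks has average gain $\Omega(\Gamma)$, then a constant fraction of it has positive gain, and so obeys $L$ exactly. If there is no large flow of this kind, duality gives a cheap increase of the weights that halves $\Gamma$. After $O(\log M)$ halvings, no light walk is short.

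One difficulty remains. The proportions hold only approximately, and a unit of flow that evades its ticks might gain $M\gg\Gamma$. We rewrite the objective with a potential so that such a unit is worth only $O(\Gamma)$.

## 3.2 The Layered Graph

Fix an input of Lemma 3.1 and let $K=(1-2\eta)X$, which is an integer.

**Subdividing Edges.** We delete the edges with $w(e)>1$ and the edges leaving $t$. For each remaining edge, let $x(e)=\lceil nXw(e)\rceil/n\le X$. We replace $e$ by a path of $\max\{1,\lceil x(e)\rceil\}$ *pieces* of capacity $u(e)$. The first piece has length $\ell(e)$ and the others have length $0$. The pieces receive values $p\in[0,1]$ that are multiples of $1/n$ and sum to $x(e)$. Finally, we add a loop with $p=1$ and $\ell=0$ at every vertex other than $t$. Call the result $G'$.

An $s$-$t$ walk $Q$ in $G'$ corresponds to a walk $P$ in $G$ of the same length with $Xw(P)\le p(Q)$. By the hypothesis of the lemma,
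$$p(Q)\le X\quad\Longrightarrow\quad w(P)\le 1\ \text{ and }\ M-\ell(Q)\le\Gamma. \tag{2}$$

**States and Actions.** A *state* is a pair $(v,j)$ with $v\in V(G')$ and $0\le j\le K$. The start state is $\sigma_0=(s,0)$. The states $(t,j)$ with $j<K$ are *arrival* states, and the states $(v,K)$ are *expired*. Both kinds are *terminal*.

A non-terminal state $(v,j)$ has one *action* $a$ for each edge $e=(v,v')$ of $G'$. We set
$$\mathrm{from}(a)=(v,j),\qquad \mathrm{stay}(a)=(v',j),\qquad \mathrm{tick}(a)=(v',j+1).$$
We write $p_a$ and $\ell_a$ for the values of $e$, and $u_a$ for its capacity if it is not a loop.

Let $N=O(mX^2)$ be the total number of states and actions. Lemma 3.1 is invariant under scaling $u$ and $F$ by a common factor. After scaling by a power of two, we assume that $F$ is an integer multiple of $32$ and that
$$F\ge2^{14}NM. \tag{3}$$

**Risk.** For a walk $Q$ from $s$ in $G'$ and a layer $j$, define
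$$\mathrm{risk}(Q,j)=(1-\eta)^{j-K}\exp\big(\eta(p(Q)-X)\big).$$

**Claim 3.2.** *The following hold.*

1. *If $p(Q)>X$, then $\mathrm{risk}(Q,j)\ge1$.*
2. *The empty walk has risk at most $1/(1000M)$ in layer $0$.*
3. *If an edge $e$ with value $p$ extends $Q$, then $(1-p)\,\mathrm{risk}(Qe,j)+p\,\mathrm{risk}(Qe,j+1)\le\mathrm{risk}(Q,j)$.*

*Proof.* Item 1 holds because $j\le K$. For item 2, we have $-\ln(1-\eta)\le\eta/(1-\eta)$ and $K\le(1-\eta)^2X$, so the risk is at most $\exp(-\eta^2X)$. In item 3, the ratio of the two sides is $\exp(\eta p)(1-\eta p)\le1$. ∎

## 3.3 A Potential on the States

For a function $\Phi$ on the states, the *regret* of an action is
$$r_a=\Phi(\mathrm{from}(a))+\ell_a-(1-p_a)\Phi(\mathrm{stay}(a))-p_a\Phi(\mathrm{tick}(a)).$$

**Lemma 3.3.** *With $O(N\log N)$ operations, we can compute a function $\Phi$ whose values are multiples of $1/N$ in $[0,M]$, such that*

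1. *$\Phi=M$ on arrival states and $\Phi=0$ on expired states,*
2. *$r_a\ge0$ for every action, and*
3. *$\Phi(v,j)-\ell(Q)\le2\Gamma+M\,\mathrm{risk}(Q,j)$ for every state $(v,j)$ and every $s$-$v$ walk $Q$ in $G'$.*

*In particular, $\Phi(\sigma_0)\le3\Gamma$.*

*Proof.* We set $\Phi(v,K)=0$ and treat the layers $j=K-1,\dots,0$ in turn. In layer $j$, vertex $t$ starts with label $M$, and every other vertex $v$ starts with label $\Phi(v,j+1)$. We repeatedly take an unfinished vertex $v'$ of largest label and fix $\Phi(v',j)$ to this label. For each non-loop edge $e=(v,v')$, we round
$$(1-p(e))\Phi(v',j)+p(e)\Phi(v',j+1)-\ell(e)$$
up to a multiple of $1/N$ and call the result the *offer* of $e$. If $v$ is unfinished and the offer exceeds its label, the offer becomes its label.

Since $\Phi(v',j+1)\le\Phi(v',j)$, the offer is at most $\Phi(v',j)$. So the values of a layer are fixed in non-increasing order and lie in $[0,M]$. It also follows that $\Phi(v,j)$ is at least the offer of $e$, even if $v$ was finished before $v'$. This proves item 2 for non-loop actions. A loop has regret $\Phi(v,j)-\Phi(v,j+1)\ge0$.

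For item 3, number the states in the order in which they are fixed. We show by induction that the $i$-th state $(v,j)$ satisfies, for every $s$-$v$ walk $Q$,
$$\Phi(v,j)\le\ell(Q)+\Gamma+M\,\mathrm{risk}(Q,j)+i/N.$$
This is trivial for expired states. For arrival states, it follows from (2) if $p(Q)\le X$, and from Claim 3.2(1) otherwise.

A non-terminal state obtained its value from an offer, or from its initial label, which corresponds to its loop. So it has an action $a$, along some edge $e$, with $r_a\le1/N$. Moreover, each of $\mathrm{stay}(a)$ and $\mathrm{tick}(a)$ that has a non-zero coefficient in $r_a$ was fixed earlier. The induction hypothesis for $Qe$ and Claim 3.2(3) give
$$\Phi(v,j)\le\tfrac1N-\ell_a+\ell(Qe)+\Gamma+M\,\mathrm{risk}(Q,j)+\tfrac{i-1}N,$$
as required. Item 3 follows since $i/N\le1\le\Gamma$. The bound on $\Phi(\sigma_0)$ then follows from Claim 3.2(2). ∎

## 3.4 From a Plan to a Flow

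A *plan* consists of an integer $0\le\nu\le F$ and values $y_a\ge0$ on the actions, where each non-loop action has an integer value $y_a\le u_a$. The *excess* of a state is
$$\mathrm{ex}(\sigma)=\nu\,\mathbf 1[\sigma=\sigma_0]+\sum_{\mathrm{stay}(a)=\sigma}(1-p_a)y_a+\sum_{\mathrm{tick}(a)=\sigma}p_ay_a-\sum_{\mathrm{from}(a)=\sigma}y_a.$$
The *defect* and the *score* of the plan are
$$\mathrm{def}=\sum_{\sigma\text{ non-terminal}}\mathrm{ex}(\sigma)^+,\qquad \mathrm{score}=\Phi(\sigma_0)\,\nu-r\cdot y-2\Gamma\cdot\mathrm{def}.$$

**Lemma 3.4.** *Given a plan of score at least $3\Gamma F/64$, we can compute outcome (a) of Lemma 3.1 with $O(NK\log N)$ operations.*

*Proof.* **Removing Cycles.** In each layer $j$, we view the non-loop actions as edges of $G'$ and apply Theorem 2.2 to obtain a circulation $y^\circ$. For each such action $a$, we decrease $y_a$ by $y^\circ_a$ and add $p_ay^\circ_a$ to the loop at $\mathrm{stay}(a)$. This loop exists whenever $y_a^\circ>0$, because $t$ lies on no cycle.

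At a state $(v,j)$, both inflow and outflow fall by $\sum_{\mathrm{stay}(a)=(v,j)}(1-p_a)y^\circ_a$. The inflow of $(v,j+1)$ is unaffected. So no excess changes. Expanding the definitions gives
$$r\cdot y=\ell\cdot y+\Phi(\sigma_0)\nu-\sum_\sigma\Phi(\sigma)\,\mathrm{ex}(\sigma).$$
As $\ell\cdot y$ has not increased, the score has not decreased.

**Moving Parcels.** A *parcel* has a positive integer mass, a walk $Q$ from $s$, and a current state. It may be cut into two parcels with the same walk. We start with one parcel of mass $\nu$ at $\sigma_0$. We process the non-terminal states layer by layer, following a topological order of the non-loop support within each layer. At a state, we do the following.

1. Hand its parcels to its actions, giving action $a$ a mass $y'_a\le\lfloor y_a\rfloor$. Any mass that remains when all actions are full is *dropped* and moves no further.
2. For each action $a$, append its edge to the walks of its parcels. Send the $\lceil p_ay'_a\rceil$ units of mass with the largest $p(Q)$ to $\mathrm{tick}(a)$, and the rest to $\mathrm{stay}(a)$.

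A loop sends all of its mass to the next layer, so no parcel reaches a state that has already been processed. A parcel is *good* if it ends in an arrival state with $\ell(Q)\le L$ and $p(Q)\le X$.

**The Good Mass.** We need three estimates.

First, the dropped mass is at most $\mathrm{def}+2N$. Indeed, the mass dropped at $\sigma$ exceeds $\mathrm{ex}(\sigma)^+$ only through the two roundings, each of which contributes less than one unit per action.

Second, the sum of mass times risk over all parcels never increases. Suppose the parcels of action $a$ contribute $\rho$ to this sum. They lie in one layer, so their risk increases with $p(Q)$. The mass that ticks therefore contributes at least $p_a\rho$. After step 2, the contribution is at most $\exp(\eta p_a)(1-\eta p_a)\rho\le\rho$. By Claim 3.2(2), the final sum is at most $F/(1000M)$.

Third, let the *worth* of a parcel with walk $Q$ at state $\sigma$ be $\Phi(\sigma)-\ell(Q)$. The sum of mass times worth starts at $\Phi(\sigma_0)\nu$. Action $a$ lowers it by at most $r_ay'_a+M$, where $M$ accounts for the rounding. Since $r_a\ge0$ and $y_a'\le y_a$, the final sum is at least $\Phi(\sigma_0)\nu-r\cdot y-NM$.

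The final worth of each parcel is bounded as follows.

| Parcel | Worth at most | Reason |
|---|---|---|
| good | $\Gamma$ | (2) |
| dropped | $2\Gamma+M\cdot\mathrm{risk}$ | Lemma 3.3(3) |
| arrived with $p(Q)>X$ | $M\cdot\mathrm{risk}$ | Claim 3.2(1) |
| arrived with $\ell(Q)>L$, or expired | $0$ | Lemma 3.3(1) |

Thus the good mass $\gamma$ satisfies
$$\Phi(\sigma_0)\nu-r\cdot y-NM\le\Gamma\gamma+2\Gamma(\mathrm{def}+2N)+F/1000.$$
Using $\Gamma\ge1$ and (3), we get
$$\gamma\ge\frac{3F}{64}-N(M+4)-\frac F{1000}\ge\frac F{32}.$$

We keep exactly $F/32$ units of good mass. By (2), their walks in $G$ are short and have weight at most $1$. The first piece of an edge $e$ has at most $K$ actions, so the load of $e$ is at most $Ku(e)\le Xu(e)$.

**Implementation.** Each action cuts at most two parcels, so there are at most $2N+1$ parcels in the end. Each has at most $K$ ticks in its history. Hence step 2 selects $O(NK)$ parcels in total.

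For a parcel we store its mass, $p(Q)$ and $\ell(Q)$, but not $Q$ itself. The parcels of a state or action form a sequence. We keep it in a balanced tree with subtree masses, subtree maxima of $p(Q)$, and lazy additive offsets for $p$ and $\ell$. Each of the following then takes $O(\log N)$ operations: concatenating two sequences, splitting at a given mass, appending an edge to all parcels, and removing a parcel of largest $p(Q)$. This gives the claimed bound.

To obtain the loads, we label every final parcel with its kept mass and undo all operations in reverse order, maintaining subtree sums of the labels. Undoing a cut adds two labels. When the sequence of action $a$ is restored, its sum is the kept mass that used $a$.

To report walks, identify a sequence of mass $x$ with the interval $[0,x)$. Each state and action maps its incoming intervals to its outgoing intervals by a piecewise translation. These maps have $O(NK)$ parts in total, and we store them in sorted tables. Each parcel also remembers its subinterval of the initial interval $[0,\nu)$. Following one point of this subinterval through the tables yields its walk, with one binary search per step. ∎

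## 3.5 Finding a Plan or a Cut

Let $b$ be the least integer with $2^b>\max_e u(e)$, for the scaled capacities. We set
$$R=2^{20}Xb,\qquad\delta=\frac{\Gamma}{16XbR},\qquad J=\frac{2\Gamma}\delta=32XbR.$$
A *ladder* is a set of parallel arcs, called *rungs* and numbered $i=0,\dots,bR$, where rung $i$ has capacity $2^{\lfloor i/R\rfloor}$.

**The Network.** Every non-loop action has an integer *price* $\mu_a\in[-J,J]$. The network $H(\mu)$ has a node for each non-terminal state, and one node $\bot$ that stands for all terminal states. A *return arc* from $\bot$ to $\sigma_0$ has capacity $F$ and cost $-\Phi(\sigma_0)$. Each non-loop action $a$ adds two nodes $a',a''$ and the following arcs:

- a *capacity arc* from $\mathrm{from}(a)$ to $a'$, with capacity $u_a$ and cost $r_a$;
- an *entry ladder* from $a'$ to $a''$, whose rung $i$ costs $p_a(i-\mu_a)\delta$;
- a *tick ladder* from $a''$ to $\mathrm{tick}(a)$, whose rung $i$ costs $(i+\mu_a)\delta$;
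- a *stay arc* from $a''$ to $\mathrm{stay}(a)$, with capacity $2^b$ and cost $0$.

Since $u_a<2^b$, stay arcs and top rungs are never saturated. All costs are multiples of $1/(16XbRnN)$, so Theorem 2.1 applies after scaling.

For an integral circulation, let $\nu$ be the flow on the return arc, $y_a$ the flow on the capacity arc of $a$, and $\tau_a$ the flow on its tick ladder. With $y=0$ on loops, $(\nu,y)$ is a plan. We define
$$\mathrm{err}_a=\tau_a-p_ay_a.$$
Action $a$ is *movable* if $\mathrm{err}_a>0$ and $\mu_a<J$, or if $\mathrm{err}_a<0$ and $\mu_a>-J$.

> **Algorithm 1: Balance**
>
> 1. Set $\mu\gets0$.
> 2. Apply Theorem 2.1 to $H(\mu)$, obtaining a circulation $g$, potentials $\pi$ and the profit $\Pi$.
> 3. If $\Pi\le\Gamma F/16$, return $\pi$.
> 4. If $\sum_{a\text{ movable}}|\mathrm{err}_a|\le F/256$, return the plan $(\nu,y)$.
> 5. For every movable $a$, set $\mu_a\gets\mu_a+\mathrm{sign}(\mathrm{err}_a)$. Go to line 2.

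We first bound the number of iterations and then analyze the two outcomes.

**Claim 3.5.** *Algorithm 1 stops after $O(X^2b^2)$ iterations.*

*Proof.* For $\mu=0$, only the return arc can have negative cost, so $\Pi\le3\Gamma F$. We show that whenever this bound holds, line 5 lowers the profit by at least $\delta F/512$. The profit is never negative, so there are $O(\Gamma/\delta)=O(X^2b^2)$ iterations.

Let line 5 change the costs from $c$ to $c+\Delta$, and let $\Pi'$ be the new profit. Call an arc *critical* if $|c^\pi|<|\Delta|$. Every arc satisfies
$$\mathrm{cap}\cdot(-c^\pi-\Delta)^+\le g\cdot(-c^\pi-\Delta)+\mathbf 1[\text{critical}]\cdot\mathrm{cap}\cdot|\Delta|.$$
To see this, let $q=-c^\pi-\Delta$. The difference $\mathrm{cap}\cdot q^+-gq$ is at most $\mathrm{cap}\cdot|q|$, and it is positive in only two cases. If $q>0$ and the arc is not saturated, then $0\le c^\pi<-\Delta$. If $q<0$ and the arc is not empty, then $-\Delta<c^\pi\le0$. In both cases the arc is critical and $|q|\le|\Delta|$.

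We sum over all arcs and apply (1) to the new costs with the old potentials. This gives
$$\Pi'\le\Pi-\delta\sum_{a\text{ movable}}|\mathrm{err}_a|+\sum_{\xi\text{ critical}}\mathrm{cap}(\xi)\,|\Delta(\xi)|. \tag{4}$$

Only rungs can be critical. Consider a ladder whose consecutive rungs differ in cost by $h$, so that $h\in\{\delta,p_a\delta\}$ and $|\Delta|\le h$. It has at most two critical rungs, and none if $h=0$. Let $Z$ be its contribution to the right-hand side of (1) for the old costs, and let rung $i$ be critical.

- If $i<2R$, the rung has capacity at most $2$, so it contributes at most $2\delta$ to (4).
- If $i\ge2R$, consider the $R$ rungs $i-2R,\dots,i-R-1$. Each has reduced cost below $-Rh$ and at least a quarter of the capacity of rung $i$. Hence $Z\ge R^2h\,2^{\lfloor i/R\rfloor}/4$, and rung $i$ contributes at most $4Z/R^2$ to (4).

There are at most $2N$ ladders, and their values $Z$ sum to at most $\Pi\le3\Gamma F$. By (3) and the choice of $R$, the last sum in (4) is therefore at most
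$$8N\delta+\frac{24\Gamma F}{R^2}=8N\delta+\frac{384}{2^{20}}\,\delta F\le\frac{\delta F}{1024}.$$
Since line 4 did not return, $\Pi'\le\Pi-\delta F/256+\delta F/1024\le\Pi-\delta F/512$. ∎

**Claim 3.6.** *A plan returned in line 4 has score at least $3\Gamma F/64$.*

*Proof.* By flow conservation in $H(\mu)$, every non-terminal state has
$$\mathrm{ex}(\sigma)=\sum_{\mathrm{stay}(a)=\sigma}\mathrm{err}_a-\sum_{\mathrm{tick}(a)=\sigma}\mathrm{err}_a.$$
Each action contributes positively to at most one state, so $\mathrm{def}\le\sum_a|\mathrm{err}_a|$.

If $a$ is not movable, then $\delta\mu_a\mathrm{err}_a=2\Gamma|\mathrm{err}_a|$. If it is movable, then $\delta\mu_a\mathrm{err}_a\ge-2\Gamma|\mathrm{err}_a|$. By the test in line 4,
$$\delta\sum_a\mu_a\mathrm{err}_a\ge2\Gamma\cdot\mathrm{def}-4\Gamma\cdot\frac F{256}.$$
The terms $i\delta$ and $p_ai\delta$ in the rung costs are non-negative. Thus
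$$\frac{\Gamma F}{16}<\Pi\le\Phi(\sigma_0)\nu-r\cdot y-\delta\sum_a\mu_a\mathrm{err}_a\le\mathrm{score}+\frac{\Gamma F}{64}.\qquad∎$$

**Claim 3.7.** *Potentials returned in line 3 yield outcome (b) of Lemma 3.1.*

*Proof.* Let $\zeta_0$ be the value of $(-c^\pi)^+$ on the return arc, and $\zeta_a$ its value on the capacity arc of $a$. Equality in (1) gives $F\zeta_0+\sum_au_a\zeta_a\le\Gamma F/16$. For $e\in E$, define
$$z(e)=\frac4\Gamma\sum_a\zeta_a,$$
where the sum ranges over the actions of all pieces of $e$ in all layers. Then $u\cdot z\le F/4$ and $\zeta_0\le\Gamma/16$.

Let $P$ be a simple $s$-$t$ path with $w(P)\le1-4\eta$ and $\mathrm{gain}(P)>\Gamma/2$. We show that $z(P)>1$. This proves the claim for simple paths, and it follows for walks by removing cycles.

The path $P$ uses no deleted edge. Its subdivision $Q$ has $p(Q)\le(1-4\eta)X+1\le(1-3\eta)X$. We follow $Q$ from $\sigma_0$ until we reach a terminal state, ticking on each action $a$ independently with probability $p_a$. By the Chernoff bound, we expire with probability at most $\exp(-\eta^2X/2)\le1/(1000M)$.

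This run defines a random cycle in $H(\mu)$, where we take the top rung of each ladder and close the cycle with the return arc. The cost of a cycle equals its reduced cost. Stay arcs and top rungs are unsaturated, so their reduced costs are non-negative. The cycle therefore always costs at least
$$-\frac\Gamma{16}-\frac\Gamma4\,z(P). \tag{5}$$

We now bound its expected cost from above. Given that the run takes action $a$, the two ladders of $a$ have expected cost
$$p_a(bR-\mu_a)\delta+p_a(bR+\mu_a)\delta=\frac{p_a\Gamma}{8X}.$$
The prices cancel, and all ladders together cost at most $\Gamma/8$ in expectation. The regrets telescope in expectation, so
$$\mathbb E\Big[\sum_{a\text{ taken}}r_a\Big]\le\Phi(\sigma_0)+\ell(P)-\mathbb E[\Phi(\text{last state})]\le\Phi(\sigma_0)-\mathrm{gain}(P)+\frac1{1000}.$$
Adding the return arc and using $1/1000\le\Gamma/16$, the expected cost is less than
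$$-\frac\Gamma2+\frac\Gamma{16}+\frac\Gamma8=-\frac{5\Gamma}{16}.$$
Comparing with (5) gives $z(P)>1$. ∎

*Proof of Lemma 3.1.* We compute $\Phi$ by Lemma 3.3 and run Algorithm 1. If it returns a plan, Claim 3.6 and Lemma 3.4 give outcome (a). Otherwise Claim 3.7 gives outcome (b). Both $X$ and $b$ are $\mathrm{poly}(\lambda)$. So by Claim 3.5, we invoke Theorem 2.1 $\mathrm{poly}(\lambda)$ times, on networks with $O(NbR)=m\,\mathrm{poly}(\lambda)$ arcs. All other work takes time $m\,\mathrm{poly}(\lambda)$. ∎

## 3.6 Putting it all together

Repeated halving removes the assumption on the gains.

**Lemma 3.8** (Oracle). *There is an integer $\kappa=\mathrm{poly}(\lambda)$, with $\kappa\ge4$, for which the following holds. Given weights $w\ge0$ and a dyadic $F>0$, each number having $\mathrm{poly}(\lambda)$ bits, we can compute in time $m^{1+o(1)}\mathrm{poly}(\lambda)$ one of the following:*

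- *(a) an $L$-flow in compact form, with dyadic values, of value $F$ and congestion at most $\kappa$, all of whose walks have $w(P)\le1$;*
- *(b) weights $z\ge0$ with $u\cdot z\le\epsilon F$, such that $(w+z)(P)\ge1-\epsilon$ for every short walk $P$.*

*Proof.* Let $T$ be the least power of two with $2^{T-1}\ge M$. We set
$$\eta=\frac\epsilon{4T},\qquad\theta_i=(1-4\eta)^i,\qquad\Gamma_i=2^{T-1-i}.$$
Starting with $z=0$, we perform steps $i=0,\dots,T-1$. We maintain the invariant that, before step $i$, every $s$-$t$ walk with $(w+z)(P)\le\theta_i$ has gain at most $\Gamma_i$. This holds initially because $\Gamma_0\ge M$.

Step $i$ applies Lemma 3.1 with weights $(w+z)/\theta_i$, bound $\Gamma_i$, and $\epsilon F/T$ in place of $F$.

- If it returns a flow, all walks of that flow have $w(P)\le\theta_i\le1$. Scaling the flow by $32T/\epsilon$ gives outcome (a) with $\kappa=32TX/\epsilon$.
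- If it returns weights $z'$, we add $\theta_iz'$ to $z$. This establishes the invariant for $i+1$ and increases $u\cdot z$ by at most $\epsilon F/T$.

After $T$ steps, every walk with $(w+z)(P)\le\theta_T$ has gain at most $1/2$, and so is not short. Since $\theta_T\ge1-\epsilon$, we have outcome (b). ∎

**Multiplicative Weights.** We keep a number $A(e)$ for each edge, initially $0$. To *record* a flow $f$ of congestion at most $\kappa$, we add $f(e)/(\kappa u(e))$ to each $A(e)$. Define
$$\omega(e)=\frac{(1+\epsilon)^{\lfloor A(e)\rfloor}}{u(e)},\qquad\Psi=\sum_e(1+\epsilon)^{A(e)},\qquad I=\kappa\lceil\epsilon^{-2}\ln m\rceil.$$
The quantity $\Psi$ is used only in the analysis, and it satisfies $u\cdot\omega\le\Psi$. Since $(1+\epsilon)^x\le1+\epsilon x$ for $x\in[0,1]$, recording $f$ increases $\Psi$ by at most
$$\frac{\epsilon(1+\epsilon)}\kappa\;\omega\cdot f. \tag{6}$$

*Proof of Theorem 1.1.* We test with Dijkstra's algorithm whether a short walk exists. If not, we return $f=0$ and $w=0$. Otherwise the optimum lies in $[1,mU]$.

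Fix a dyadic guess $F$. For $I$ rounds, we call Lemma 3.8 with $F$ and $w=F\omega/(u\cdot\omega)$, and we record the returned flow. If a call has outcome (b), we stop. In that case $(w+z)/(1-\epsilon)$ is a moving cut of size at most $\frac{1+\epsilon}{1-\epsilon}F$.

Otherwise, every recorded flow has $w\cdot f\le F$, that is, $\omega\cdot f\le u\cdot\omega\le\Psi$. By (6), the final values satisfy
$$A(e)\ln(1+\epsilon)\le\ln\Psi\le\ln m+I\epsilon(1+\epsilon)/\kappa.$$
The average of the $I$ flows has value $F$ and congestion $\max_e\kappa A(e)/I$. Since $\ln(1+\epsilon)\ge\epsilon/(1+\epsilon)$, this congestion is at most $(1+\epsilon)(1+2\epsilon)$. Dividing by that factor gives a feasible $L$-flow.

We try $F=(1+\epsilon)^i/4$ for $i=0,1,\dots$ until a guess yields a cut. The first guess does not, since its cut would have size less than $1$. Every guess above $3mU$ does. We return the cut of the last guess and the flow of the guess before it. The size of the cut exceeds the value of the flow by a factor of at most
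$$\frac{(1+\epsilon)^3(1+2\epsilon)}{1-\epsilon}=1+O(\epsilon).$$
We made $\mathrm{poly}(\lambda)$ calls to Lemma 3.8. Rescaling $\epsilon$ by a constant completes the proof. ∎

# 4 A Deterministic Algorithm for Length-Bounded Concurrent Flow

In this section, we prove Theorem 1.2. We reuse $A$, $\omega$, $\Psi$ and $I$, taking for $\kappa$ the largest value that Lemma 3.8 gives for any commodity. If some commodity has no short walk, the optimum $\alpha^*$ is $0$. Otherwise $1/(kU)\le\alpha^*\le mU$. Let
$$\beta=\frac{(1+\epsilon)^2}{1-2\epsilon},\qquad C=(1+\epsilon)\Big(\epsilon+\frac\beta{1-\epsilon}\Big)=1+O(\epsilon).$$

**The Algorithm.** Fix a dyadic guess $\alpha$ and let $D_i=\alpha d_i$. We run $I$ rounds, each of which treats the commodities $i=1,\dots,k$ in turn.

For commodity $i$, we call Lemma 3.8 with value $D_i$ and weights $\omega/x$, for $x=(1+\epsilon)^j/(2U)$ and $j=0,1,\dots$. We stop at the first call that returns a flow $f_i$, and record that flow. The call with $j=0$ cannot return a flow, because every edge has $\omega(e)\ge1/U$.

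We *reject* the guess if a call with $xD_i>2\,u\cdot\omega$ has outcome (b), or if some $A(e)$ exceeds $CI/\kappa$. If the guess is not rejected, averaging over the rounds routes all demands $D_i$ with joint congestion at most $C$.

**Claim 4.1.** *No guess $\alpha\le\alpha^*$ is rejected.*

*Proof.* Let $f_1^*,\dots,f_k^*$ route the demands $D_i$ within the capacities. If the call for commodity $i$ and threshold $x$ has outcome (b), then
$$(1-\epsilon)D_i\le(\omega/x+z)\cdot f_i^*\le\omega\cdot f_i^*/x+\epsilon D_i.$$
Hence $xD_i\le\omega\cdot f_i^*/(1-2\epsilon)\le2\,u\cdot\omega$, and the first reason for rejection never occurs. Applying this bound to the last call with outcome (b) also shows that
$$\omega\cdot f_i\le\frac{1+\epsilon}{1-2\epsilon}\;\omega\cdot f_i^*.$$

Now consider a run that ignores the second reason for rejection. Let $\Psi$ and $\Psi'$ be the values before and after a round. The weights $\omega$ only grow and $\sum_if_i^*\le u$, so (6) gives $\Psi'-\Psi\le(\epsilon\beta/\kappa)\Psi'$. As $\beta\le4\le\kappa$, a round increases $\ln\Psi$ by at most $\epsilon\beta/(\kappa(1-\epsilon))$. After $I$ rounds,
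$$A(e)\le\frac{1+\epsilon}{\epsilon}\Big(\ln m+\frac{I\epsilon\beta}{\kappa(1-\epsilon)}\Big)\le\frac{CI}\kappa.$$
Since $A(e)$ never decreases, the second reason does not occur either. ∎

*Proof of Theorem 1.2.* Let $\alpha_0$ be a power of two in $[1/(2kU),1/(kU)]$. We try all guesses $\alpha_0(1+\epsilon)^j\le mU$ with $j\ge0$. By Claim 4.1, the largest guess that is not rejected is at least $\alpha^*/(1+\epsilon)$. Dividing its flows by $C$ gives a $(1-O(\epsilon))$-approximation.

Until a guess is rejected, $\log(u\cdot\omega)$ is $\mathrm{poly}(\lambda)$, so each search over $x$ makes $\mathrm{poly}(\lambda)$ calls. All recorded loads are dyadic, so the numbers $A(e)$ keep $\mathrm{poly}(\lambda)$ bits. In total we make $k\,\mathrm{poly}(\lambda)$ calls to Lemma 3.8. Rescaling $\epsilon$ completes the proof. ∎

# 5 Conclusion

We have shown that a length bound on every route of a flow costs only a factor $\mathrm{poly}(\lambda)$ over minimum-cost flow, provided the value may be approximated. This leaves the following questions.

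**Dependence on the Accuracy.** Our algorithm nests three loops, and its polynomial in $1/\epsilon$ has high degree. We do not know whether $m^{1+o(1)}\epsilon^{-2}\,\mathrm{polylog}(LU)$ time is possible.

**Real Lengths.** Both the number of halvings and the number of layers grow with $\log L$. Removing this dependence while keeping the bound exact seems to need a different argument.

**Parallel Algorithms.** The algorithm of [HHS23] has depth $\tilde O(\mathrm{poly}(L,1/\epsilon))$, while ours is sequential. It would be interesting to achieve comparable depth with work that depends only polylogarithmically on $L$.
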